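\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\tO}{\tilde{O}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}

\title{\bf Testing Membership in Linear Matroid Polytopes\\ in Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matroid membership problem, studied by Cunningham (1984), asks whether a vector lies in the independent set polytope of a matroid and, if it does not, for a most violated inequality. We solve it exactly with $\tO(nr^{\omega-1}\log D)$ field operations when the matroid is represented by an $r\times n$ matrix. Here $D$ is a common denominator of the vector and $\omega$ is the matrix multiplication exponent. The algorithm is randomized. The best earlier bound that is polynomial in $\log D$ is at least cubic in $n$, and is $\tO(n^{\omega+1})$ when $r=\Theta(n)$.

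With one more logarithmic factor we compute the principal partition of a capacitated linear matroid, and hence its strength and fractional arboricity. For integer vectors, this decides in nearly matrix multiplication time whether approximate Forster transforms exist. We also round a point of the polytope with $\ell$-bit coordinates to a random independent set, preserving all marginals exactly, with $\tO(n^\omega\ell)$ expected operations.
\end{abstract}

\section{Introduction}

Edmonds \cite{Edmonds} showed that the convex hull of the independent sets of a matroid is described by its rank inequalities. Finding a most violated inequality for a given vector is the \emph{matroid membership problem}. It is the separation problem for linear programs with a matroid constraint, and it underlies the packing and covering of bases under capacities \cite{Schrijver}. Its parametric version is the principal partition \cite{FujishigeSurvey}. For a configuration of real vectors, it determines whether the vectors can be brought close to radial isotropic position \cite{Barthe,Forster,HardtMoitra}.

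The problem can be solved in polynomial time by the ellipsoid method \cite{GLS}. Cunningham \cite{Cunningham} gave a combinatorial, strongly polynomial algorithm. For a matroid of rank $r$ on $n$ elements, Narayanan \cite{Narayanan} obtained a bound of $O(n^3r^2)$ independence queries, and Frank and Mikl\'os \cite{FrankMiklos} later gave a push-relabel algorithm. For linear matroids, the best bound known to us comes from the cutting plane method of Lee, Sidford and Wong \cite{LSW}. Up to logarithmic factors, it computes $n$ greedy bases and spends an additional $n^3$ time. This totals $\tO(n^{\omega+1})$ when $r=\Theta(n)$ and the denominator is polynomially bounded.

Faster algorithms are known if the capacities are small or if an approximate answer suffices. Quanrud \cite{Quanrud} gave exact algorithms whose cost is polynomial in the numerical value of the capacities, and approximation algorithms whose cost is polynomial in the inverse of the error. The operator scaling algorithm of Garg, Gurvits, Oliveira and Wigderson \cite{GGOW} handles the more general Brascamp--Lieb polytopes in time polynomial in the denominator. For rank-one data, which include linear matroids, Iwamasa, Oki and Soma \cite{IOS} avoid this dependence by using submodular flows.

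Without capacities, the fastest methods for linear matroids are algebraic. Following Lov\'asz \cite{Lovasz}, they express the optimum as the rank of a matrix with random entries. Harvey \cite{Harvey} solved linear matroid intersection in this way with $\tO(nr^{\omega-1})$ operations, and Cheung, Kwok and Lau \cite{CKL} gave an algebraic algorithm for packing bases. A vector with denominator $D$ asks for $D$ independent sets at once, so the corresponding matrix has $rD$ rows. It is natural to ask whether capacities really cost more than a single matroid intersection.

\subsection{Our results}

We show that they cost only logarithmic factors more. Given an $r\times n$ matrix over any field and a nonnegative vector with denominator $D\ge2$, our algorithm finds a most violated rank inequality with $\tO(nr^{\omega-1}\log D)$ field operations (Theorem~\ref{thm:main}). Computing the rank of the matrix is a special case. So for $n=\Theta(r)$, a polynomial improvement would give a polynomially faster algorithm for matrix rank.

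The algorithm is Monte Carlo, and it is not strongly polynomial. It computes in a field $\bK$ that contains the input field $\bF$ and has at least $(nD)^{O(1)}$ elements. If $\bF$ is small, then $\bK$ is an extension of degree $O(\log nD)$, and the cost in $\bF$-operations grows by a factor $\log(nD)\cdot(\log\log nD)^{O(1)}$.

Three applications follow. For integer capacities at most $U$, we compute the principal partition, the strength and the fractional arboricity with $\tO(nr^{\omega-1}\log^2U)$ operations. For a matrix of $b$-bit integers, the same problems take $nr^{\omega-1}+nrb$ bit operations, up to logarithmic factors. Lastly, a point of the polytope with $\ell$-bit coordinates can be rounded without loss in $\tO(n^\omega\ell)$ expected operations. This last bound does not improve when $r$ is small.

The algorithm reads the capacities one bit at a time. For each bit it replaces the current matroid by a minor of its union with itself, so the ground set never grows. The rank, however, can grow from $r$ to $\Theta(n)$. To avoid paying for this, we describe each matroid by the values of vectors of $r$ polynomials, and we form the union by the substitution $t\mapsto t^2-t$. The substitution doubles the degrees but leaves the number of polynomials unchanged.

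Several ingredients are known. Representing a matroid union by stacking generically scaled matrices is classical \cite{Schrijver}. Square roots were used in place of indeterminates by Chen and Kao \cite{ChenKao} and by Lewin and Vadhan \cite{LewinVadhan}. Polynomials also encode many copies of an instance in the parallel matching criterion of Chatterjee, Ghosh, Gurjar, Raj and Thierauf; see Kopparty and Saraf \cite{KoppartySaraf}. Our contractions are carried out by the interpolation algorithm of Jeannerod, Neiger, Schost and Villard \cite{JNSV}.

\subsection{Notation and Basic Facts}

The ground set is $E$, and $n=|E|$. We write $\one_S$ for the indicator vector of $S\subseteq E$, and $x(S)$ for $\sum_{e\in S}x_e$. If the columns of $W$ are indexed by $E$, then $W_e$ is a column, $W_S$ is the submatrix with columns $S$, and $\rho_W(S)=\rank W_S$. A set $S$ is independent in $W$ if $\rho_W(S)=|S|$. For matrices $G$ and $H$ with the same number of rows,
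\begin{equation}\label{eq:rank}
\rank\,(G\;\;H)~=~\rank G+\dim\{wH : wG=0\},
\end{equation}
where $w$ ranges over row vectors. The zero polynomial has degree $-\infty$.

We fix $\omega$ so that $m\times m$ matrices can be multiplied with $O(m^\omega)$ operations, and $\tO$ hides factors $\log^{O(1)}n$. Given an $r\times n$ matrix with $r\le n$, Gaussian elimination produces a full-row-rank representation of any specified minor of its matroid with $\tO(nr^{\omega-1})$ operations \cite{IMH}. Evaluation and interpolation at $b\le n$ points, for degrees $O(b)$, take $\tO(b)$ operations \cite{GG}. Two $r\times r$ polynomial matrices of degree less than $b$ can be multiplied with $\tO(r^\omega b)$ operations \cite{CantorKaltofen}.

We use two further results. The first is the matroid union theorem, applied after replacing each $e$ by $m_e$ parallel copies.

\begin{fact}[Matroid union; see {\cite[Chapter 42]{Schrijver}}]\label{fact:union}
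Let $m\in\bZ_{\ge0}^E$. The maximum of $|I_1|+|I_2|$ over sets $I_1,I_2$ that are independent in $W$ and satisfy $\one_{I_1}+\one_{I_2}\le m$ equals
\[
\min_{T\subseteq E}\;\bigl(2\rho_W(T)+m(E\setminus T)\bigr).
\]
\end{fact}

For a shift $s\in\bZ^r$ and a row vector $w\in\bK[t]^r$, let $\deg_s w=\max_h(\deg w_h+s_h)$.

\begin{fact}[Interpolation bases \cite{JNSV}]\label{fact:interp}
Let $B$ be an $r\times n$ matrix over $\bK$ with $r\le n$, let $z\in\bK^E$, and let $s\in\bZ^r$. Put
\[
\Lambda=\{w\in\bK[t]^r : w(z_e)B_e=0\text{ for all }e\in E\}.
\]
With $\tO(nr^{\omega-1})$ operations, one can deterministically compute an $r\times r$ polynomial matrix $P$ such that:
\begin{enumerate}
\item[(1)] the rows of $P$ are a basis of the $\bK[t]$-module $\Lambda$;
\item[(2)] $\deg_s(uP)=\max_i(\deg u_i+\deg_sP_{i,*})$ for every $u\in\bK[t]^r$;
\item[(3)] the degrees of the columns of $P$ sum to at most $n$.
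\end{enumerate}
\end{fact}

Here $P$ is the $s$-Popov interpolation basis for $B$ and the diagonal matrix $\diag(z)$. Item (2) is the predictable degree property of shifted reduced matrices.

\section{Matroid Membership}

\subsection{Definitions}

An instance consists of an $r\times n$ matrix $A$ over $\bF$, with $r\le n$, and a vector $x\ge0$ such that $Dx$ is integral. Write $\rho=\rho_A$. The \emph{independent set polytope} is
\[
\mathcal P(A)=\{y\ge 0 : y(S)\le\rho(S)\text{ for all }S\subseteq E\},
\]
and the \emph{base polytope} is its face $y(E)=\rho(E)$. The function $\rho-x$ is submodular, so it has a unique largest minimizer $S^*$. Our task is to find $S^*$. If $x(S^*)=\rho(S^*)$, then $x\in\mathcal P(A)$. Otherwise $S^*$ gives a most violated inequality.

Call an instance \emph{dyadic} if $x=c/2^\ell$ for integers $0\le c_e<2^\ell$.

\begin{lemma}\label{lem:dyadic}
With $\tO(nr^{\omega-1})$ operations, any instance can be reduced to a dyadic instance with $\ell=\lceil\log_2 nD\rceil$.
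\end{lemma}

\begin{proof}
Adding an element with $x_e\ge1$ to a set never increases $\rho-x$, so all such elements belong to $S^*$. Contract them. Now $x_e\le1-1/D$ for every $e$, and therefore $c_e=\lceil2^\ell x_e\rceil$ is less than $2^\ell$.

Let $\eta=c/2^\ell-x$. Then $\eta\ge0$ and $\eta(E)<1/D$. The values of $\rho-x$ are multiples of $1/D$, so every minimizer of $\rho-x-\eta$ minimizes $\rho-x$, and hence is contained in $S^*$. Among the minimizers of $\rho-x$, the set $S^*$ has the greatest value of $\eta$. Thus $S^*$ is also the largest minimizer of $\rho-x-\eta$.
\end{proof}

\subsection{Doubled Matrices}

Let $W$ be a matrix with columns $E$, let $X=\diag(\xi_e : e\in E)$, and let $C,S\subseteq E$. Define
\[
\Delta(W,X,C,S)=\begin{pmatrix} W_C & W_S\\ (W(I-X))_C & (WX)_S\end{pmatrix}.
\]
An element of $C\cap S$ contributes two columns. The next lemma shows that this matrix represents the union of the matroid of $W$ with itself, under a condition weaker than algebraic independence of the $\xi_e$.

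\begin{lemma}[Doubling Lemma]\label{lem:double}
Let $m=\one_C+\one_S$. For any $X$,
\[
\rank\Delta(W,X,C,S)~\le~\min_{T\subseteq E}\;\bigl(2\rho_W(T)+m(E\setminus T)\bigr).
\]
Equality holds if the entries of $W$ lie in a subfield $K$ over which the $2^n$ products $\prod_{e\in J}\xi_e$, for $J\subseteq E$, are linearly independent.
\end{lemma}

\begin{proof}
The columns contributed by $T$ lie in the direct sum of two copies of the column space of $W_T$. There are $m(E\setminus T)$ other columns. This proves the inequality.

For equality, take optimal sets $I_1,I_2$ from Fact~\ref{fact:union}. We exhibit $|I_1|+|I_2|$ independent vectors in the column space of $\Delta$.
\begin{itemize}
\item If $e\in I_1\cap I_2$, then $m_e=2$ and both columns of $e$ are present. Since $1$ and $\xi_e$ are linearly independent over $K$, we have $\xi_e\ne1-\xi_e$. The two columns therefore span $\binom{W_e}{0}$ and $\binom{0}{W_e}$, and we take these two vectors.
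\item If $e$ lies in exactly one of $I_1,I_2$, then we take a column $\binom{W_e}{y_eW_e}$ of $\Delta$, where $y_e\in\{\xi_e,1-\xi_e\}$.
\end{itemize}

For $i=1,2$, choose a nonsingular square submatrix $N_i$ of $W$ with column set $I_i$. Restrict the chosen vectors to the rows of $N_1$ in the upper half and the rows of $N_2$ in the lower half. The resulting determinant is a multilinear polynomial in the $y_e$ with coefficients in $K$. The coefficient of $\prod_{e\in I_2\setminus I_1}y_e$ is $\pm\det N_1\det N_2$, which is nonzero. Replacing some variables $y$ by $1-y$ keeps a multilinear polynomial multilinear and nonzero. So the determinant is a nontrivial $K$-linear combination of products $\prod_{e\in J}\xi_e$, and it does not vanish.
\end{proof}

\subsection{Algebraic Structure}

Fix a dyadic instance. For $0\le j\le\ell$, let $c_j=\lfloor c/2^j\rfloor$, taken coordinatewise, and let $C_j$ be the set of coordinates where $c_j$ is odd. Thus $c_0=c$, $c_\ell=0$, and $c_j=2c_{j+1}+\one_{C_j}$.

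Let $\pi(t)=t^2-t$, and note that $\pi(1-t)=\pi(t)$. Given values $q_e$ for $e\in E$, define
\[
p_{0,e}=q_e,\qquad p_{j+1,e}=\pi(p_{j,e}),\qquad X_j=\diag(p_{j,e} : e\in E).
\]
We now define matrices $G_j$ and $H_j$, each with $r2^{\ell-j}$ rows. Let $H_\ell=A$, and let $G_\ell$ have no columns. For $j<\ell$, let
\[
G_j=\begin{pmatrix} G_{j+1}&0&(H_{j+1})_{C_j}\\ 0&G_{j+1}&(H_{j+1}(I-X_j))_{C_j}\end{pmatrix},
\qquad
H_j=\begin{pmatrix}H_{j+1}\\ H_{j+1}X_j\end{pmatrix}.
\]
The matrix $G_j$ has $c_j(E)$ columns, and the columns of $H_j$ are indexed by $E$. These matrices appear only in the analysis. The quantities of interest are
\[
R_j(S)=\rank\,\bigl(G_j\;\;(H_j)_S\bigr)
\qquad\text{and}\qquad
\cU_j=\{wH_j : wG_j=0\}.
\]
Although $G_j$ and $H_j$ may be exponentially large, $\cU_j$ consists of vectors of length $n$.

\begin{lemma}\label{lem:rec}
Let the values $q_e$ be arbitrary, let $j<\ell$, and let $W$ have row space $\cU_{j+1}$. Then
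\begin{align}
\cU_j&=\bigl\{v+v'X_j : v,v'\in\cU_{j+1},\ \ v_e+(1-p_{j,e})v'_e=0\text{ for all }e\in C_j\bigr\},\label{eq:space}\\
R_{j+1}(S)&=R_{j+1}(\emptyset)+\rho_W(S),\label{eq:contract}\\
R_j(S)&=2R_{j+1}(\emptyset)+\rank\Delta(W,X_j,C_j,S).\label{eq:step}
\end{align}
\end{lemma}

\begin{proof}
A row vector $(w,w')$ annihilates the first two block columns of $G_j$ iff $wG_{j+1}=w'G_{j+1}=0$. For such vectors, $v=wH_{j+1}$ and $v'=w'H_{j+1}$ range independently over $\cU_{j+1}$. This gives Eq.~\eqref{eq:space}. Eq.~\eqref{eq:contract} is an instance of Eq.~\eqref{eq:rank}. For Eq.~\eqref{eq:step}, apply Eq.~\eqref{eq:rank} with $G$ equal to the first two block columns of $G_j$, and with $H$ equal to the remaining columns of $(G_j\;\;(H_j)_S)$. The space $\{wH : wG=0\}$ is then the row space of $\Delta(W,X_j,C_j,S)$.
\end{proof}

\begin{theorem}\label{thm:rank}
Suppose that the $q_e$ are independent indeterminates over $\bF$. Then, for all $j$ and $S$,
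\[
R_j(S)~=~\min_{T\subseteq E}\;\bigl(2^{\ell-j}\rho(T)+c_j(E\setminus T)+|S\setminus T|\bigr).
\]
\end{theorem}

\begin{proof}
We use downward induction on $j$. For $j=\ell$, both sides equal $\rho(S)$.

Let $j<\ell$, and let $K=\bF(p_{j+1,e} : e\in E)$. The entries of $G_{j+1}$ and $H_{j+1}$ lie in $K$, so $\cU_{j+1}$ is the row space of a matrix $W$ over $K$. The ring $\bF[t]$ is a free module over $\bF[\pi(t)]$ with basis $1,t$. The $p_{j,e}$ are algebraically independent, since they are nonconstant polynomials in distinct indeterminates. Hence $\bF[p_{j,e} : e\in E]$ is a free module over $\bF[p_{j+1,e} : e\in E]$, with the products $\prod_{e\in J}p_{j,e}$ as a basis. By clearing denominators, these products are linearly independent over $K$.

Equality therefore holds in the doubling lemma. Together with Eqs.~\eqref{eq:contract} and~\eqref{eq:step} and the inductive hypothesis, it gives
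\begin{align*}
R_j(S)&=\min_{T'}\;\bigl(2R_{j+1}(T')+|C_j\setminus T'|+|S\setminus T'|\bigr)\\
&=\min_{T,T'}\;\bigl(2^{\ell-j}\rho(T)+2c_{j+1}(E\setminus T)+2|T'\setminus T|+|C_j\setminus T'|+|S\setminus T'|\bigr).
\end{align*}
For fixed $T$, the last three terms sum to at least $|C_j\setminus T|+|S\setminus T|$, with equality at $T'=T$. The theorem follows because $c_j=2c_{j+1}+\one_{C_j}$.
\end{proof}

\subsection{Random Substitution}

Say that a subspace of $\bK^E$ \emph{vanishes at} $e$ if all its vectors are zero in coordinate $e$.

\begin{corollary}\label{cor:random}
Choose the $q_e$ independently and uniformly from a finite set $\Sigma\subseteq\bK$. With probability at least $1-3n^24^\ell/|\Sigma|$, all of the following hold.
\begin{enumerate}
\item[(1)] $S^*$ is the set of elements at which $\cU_0$ vanishes.
\item[(2)] $\rank G_0=\min_T\bigl(2^\ell\rho(T)+c(E\setminus T)\bigr)$.
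\item[(3)] For each $j$, the $n$ points $p_{j,e}$ are distinct.
\end{enumerate}
\end{corollary}

\begin{proof}
By Eq.~\eqref{eq:rank}, $\cU_0$ vanishes at $e$ iff $R_0(\{e\})=R_0(\emptyset)$. Suppose first that the $q_e$ are indeterminates. By Theorem~\ref{thm:rank}, this equality holds iff $e$ belongs to some minimizer of $2^\ell\rho(T)+c(E\setminus T)$, that is, iff $e\in S^*$. So (1) and (2) hold whenever the substitution preserves the $n+1$ ranks $R_0(\emptyset)$ and $R_0(\{e\})$.

The entries of $G_0$ and $H_0$ are polynomials in $q$ of degree at most $\sum_{j<\ell}2^j<2^\ell$. There are $r2^\ell$ rows, so every minor has degree at most $r4^\ell$. Substitution cannot increase a rank. By the Schwartz--Zippel lemma, it decreases a given one with probability at most $r4^\ell/|\Sigma|$.

For (3), it suffices that the points $p_{\ell,e}$ are distinct. Each difference $p_{\ell,e}-p_{\ell,e'}$ is a nonzero polynomial of degree $2^\ell$. The total failure probability is at most $\bigl((n+1)r4^\ell+n^22^\ell\bigr)/|\Sigma|\le3n^24^\ell/|\Sigma|$.
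\end{proof}

\section{Membership Algorithm}

Eq.~\eqref{eq:space} already yields an algorithm. Starting from the row space of $A$, compute $\cU_{\ell-1},\dots,\cU_0$ in turn by Gaussian elimination, at a cost of $\tO(n^\omega)$ operations each. To reduce this cost to $\tO(nr^{\omega-1})$, we cannot afford to write down a basis of $\cU_j$, which may have $\Theta(n^2)$ entries. We store the space in the following form.

A \emph{presentation} of $\cU_j$ is a pair $(B,k)$, where $B$ is an $r\times n$ matrix over $\bK$ and $k\in\bZ^r$, such that
\[
\cU_j=\bigl\{\,(u(p_{j,e})B_e)_{e\in E} : u\in\bK[t]^r,\ \deg u_i<k_i\text{ for all }i\,\bigr\}.
\]
For example, $(A,\one)$ is a presentation of $\cU_\ell$. We may always assume that $0\le k_i\le n$. Indeed, any $k_i\le0$ forces $u_i=0$, and $u_i$ can be reduced modulo $\prod_e(t-p_{j,e})$ without changing its values.

\begin{lemma}[Update Lemma]\label{lem:update}
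Let $(B,k)$ be a presentation of $\cU_{j+1}$, and let $s=-2k$. Let $P$ be the basis given by Fact~\ref{fact:interp}, with shift $s$, for the module
\[
\Lambda=\{w\in\bK[t]^r : w(1-p_{j,e})B_e=0\text{ for all }e\in C_j\}.
\]
Define $B'_e=P(p_{j,e})B_e$ and $k'_i=-\deg_sP_{i,*}$. Then $(B',k')$ is a presentation of $\cU_j$.
\end{lemma}

Here Fact~\ref{fact:interp} is applied with the columns of $B$ outside $C_j$ replaced by zero.

\begin{proof}
Let $u,u'\in\bK[t]^r$ obey the degree bounds $k$, and let $v,v'\in\cU_{j+1}$ be the vectors that they define. Set
\[
w(t)=u(\pi(t))+t\,u'(\pi(t)).
\]
The polynomials $\pi^a$ and $t\pi^a$, for $0\le a<k_i$, have degrees $0,1,\dots,2k_i-1$. Hence $(u,u')\mapsto w$ is a bijection onto the vectors with $\deg w_i<2k_i$ for all $i$. These are exactly the vectors with $\deg_sw<0$.

The map $\pi$ sends both $p_{j,e}$ and $1-p_{j,e}$ to $p_{j+1,e}$. Therefore
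\[
w(p_{j,e})B_e=v_e+p_{j,e}v'_e
\qquad\text{and}\qquad
w(1-p_{j,e})B_e=v_e+(1-p_{j,e})v'_e.
\]
Comparing with Eq.~\eqref{eq:space}, we obtain
\[
\cU_j=\bigl\{\,(w(p_{j,e})B_e)_{e\in E} : w\in\Lambda,\ \deg_sw<0\,\bigr\}.
\]
By Fact~\ref{fact:interp}(1), the members of $\Lambda$ are the products $w=\hat uP$ with $\hat u\in\bK[t]^r$. By Fact~\ref{fact:interp}(2), $\deg_sw<0$ iff $\deg\hat u_i<k'_i$ for all $i$. Finally, $w(p_{j,e})B_e=\hat u(p_{j,e})B'_e$.
\end{proof}

It remains to compute $B'$. Evaluating the whole matrix $P$ at all $n$ points would produce $nr^2$ values, which is too many. We use the standard device of partial linearization, and then treat all points with a single matrix product.

\begin{lemma}\label{lem:eval}
Let $P$ be an $r\times r$ polynomial matrix whose column degrees sum to at most $n$, where $r\le n$. Let $p_e$, for $e\in E$, be distinct points. Then all vectors $P(p_e)B_e$ can be computed with $\tO(nr^{\omega-1})$ operations.
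\end{lemma}

\begin{proof}
Let $b=\lceil n/r\rceil$. Write column $h$ of $P$ as $\sum_at^{ab}\bar P_{(h,a)}$, where each vector $\bar P_{(h,a)}$ has degree less than $b$. These vectors form a matrix $\bar P$ with at most $r+n/b\le2r$ columns. Let $\bar B$ have the entry $p_e^{ab}B_{h,e}$ in row $(h,a)$ and column $e$. Then $P(p_e)B_e=\bar P(p_e)\bar B_e$.

Partition $E$ into at most $r$ groups, each of size at most $b$. For each group $g$, interpolate a polynomial column vector $Q_g$ of degree less than $b$ such that $Q_g(p_e)=\bar B_e$ for all $e\in g$. Let $Q$ be the matrix with columns $Q_g$, and compute $\bar PQ$. For $e\in g$, the required vector is column $g$ of this product, evaluated at $p_e$.

The product costs $\tO(r^\omega b)=\tO(nr^{\omega-1})$ operations. The other steps cost $\tO(r^2b)=\tO(nr)$.
\end{proof}

The complete algorithm is as follows.
\begin{enumerate}
\item[(1)] Reduce to a dyadic instance by Lemma~\ref{lem:dyadic}, and give $A$ full row rank. (If the rank is zero, every element belongs to $S^*$.)
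\item[(2)] Choose the $q_e$ at random from $\Sigma$ and compute all points $p_{j,e}$. Report failure if the points $p_{\ell,e}$ are not distinct.
\item[(3)] Set $(B,k)=(A,\one)$. For $j=\ell-1,\dots,0$, replace $(B,k)$ by the pair $(B',k')$ of the update lemma, and clip each $k_i$ to the range $[0,n]$.
\item[(4)] Output the elements $e$ such that $B_{i,e}=0$ for every $i$ with $k_i>0$, together with the elements contracted in step (1).
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $A$ be an $r\times n$ matrix with $r\le n$, and let $x\ge0$ have common denominator $D\ge2$. If $|\Sigma|\ge12n^4D^2/\varepsilon$, then with probability at least $1-\varepsilon$ the algorithm outputs the largest minimizer of $\rho-x$. It uses $\tO(nr^{\omega-1}\log D)$ operations in $\bK$.
\end{theorem}

\begin{proof}
By the update lemma, step (3) ends with a presentation of $\cU_0$. Step (4) lists the elements at which $\cU_0$ vanishes. Since $2^\ell<2nD$, correctness follows from Lemma~\ref{lem:dyadic} and Corollary~\ref{cor:random}. There are $\ell=O(\log nD)$ iterations, and each costs $\tO(nr^{\omega-1})$ operations by Fact~\ref{fact:interp} and Lemma~\ref{lem:eval}.
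\end{proof}

One further rank computation gives $\rho(S^*)$, and thus decides membership.

\section{Applications}

\subsection{Principal Partition}

Suppose that $A$ has no zero column, and let $c\in\{1,\dots,U\}^E$ be capacities, where $U\ge2$. For $\lambda\ge0$, let $F(\lambda)$ be the largest minimizer of $\lambda\rho-c$.

\begin{fact}[Fujishige \cite{Fujishige,FujishigeSurvey}]\label{fact:lex}
A unique point $y$ of the base polytope minimizes $\sum_ey_e^2/c_e$, and all its coordinates are positive. Define the \emph{density} of $e$ by $\delta(e)=c_e/y_e$. Then, for every $\lambda\ge0$,
\[
F(\lambda)=\{e : \delta(e)\ge\lambda\}
\qquad\text{and}\qquad
y(F(\lambda))=\rho(F(\lambda)).
\]
\end{fact}

The level sets of $\delta$ form the \emph{principal partition}. The largest density is the fractional arboricity $\max_Sc(S)/\rho(S)$. The smallest is the strength $\min_Sc(E\setminus S)/(\rho(E)-\rho(S))$. In both formulas, $S$ ranges over the sets with a positive denominator.

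\begin{theorem}\label{thm:pp}
With high probability, all densities can be computed with $\tO(nr^{\omega-1}\log^2U)$ operations in a field $\bK\supseteq\bF$ with at least $(nU)^{O(1)}$ elements.
\end{theorem}

\begin{proof}
We bisect the range of densities. To an interval $[\lambda_1,\lambda_2)$ we attach the minor obtained by restricting to $F(\lambda_1)$ and contracting $F(\lambda_2)$. Its elements are those with density in the interval. The first interval is $[0,2^m)$, where $2^m$ is the least power of two exceeding $nU$, and its minor is the whole matroid.

Let $\lambda$ be the midpoint of an interval. Since $F(\lambda_2)\subseteq F(\lambda)\subseteq F(\lambda_1)$, applying Theorem~\ref{thm:main} to the minor with $x=c/\lambda$ yields $F(\lambda)\setminus F(\lambda_2)$. Gaussian elimination then gives the minors of the two half-intervals. We discard any that are empty.

By Fact~\ref{fact:lex}, the density of a level set $L$ is $c(L)/y(L)$, and $y(L)$ is an integer between $1$ and $r$. Distinct densities therefore differ by at least $1/r^2$. After $O(\log nU)$ rounds, each remaining minor is a single level set, and its density is its total capacity divided by its rank.

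In each round the minors have disjoint ground sets and rank at most $r$, and all denominators are $(nU)^{O(1)}$. A round thus costs $\tO(nr^{\omega-1}\log U)$ operations. A union bound over the $O(n\log nU)$ calls completes the proof.
\end{proof}

\subsection{Integer Matrices and Forster Transforms}

Over the rationals, we keep the intermediate numbers short by reducing modulo a prime. It is not necessary to preserve the whole matroid.

\begin{corollary}\label{cor:bits}
If the entries of $A$ are $b$-bit integers, then with high probability all densities can be computed with $(nr^{\omega-1}+nrb)\log^{O(1)}(nbU)$ bit operations.
\end{corollary}

\begin{proof}
By Carath\'eodory's theorem, the point $y$ of Fact~\ref{fact:lex} is a convex combination of at most $n$ bases. For each of them, fix a nonzero minor that certifies its independence. By Hadamard's bound, the product of these minors has $O(nr(b+\log r))$ bits. Choose a random prime in $[Z,2Z]$, where $Z$ is a sufficiently large polynomial in $nbU$. With high probability it does not divide the product.

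In that case the reduction of $A$ modulo the prime has the same rank as $A$. Its base polytope contains $y$ and is contained in the base polytope of $A$. The two matrices therefore have the same point $y$ and the same densities. Now apply Theorem~\ref{thm:pp} over the prime field.
\end{proof}

Suppose that the columns of $A$ are nonzero and span $\mathbb R^r$. An \emph{$\varepsilon$-approximate Forster transform} is an invertible matrix $T$ such that the unit vectors $v_e=TA_e/\|TA_e\|$ satisfy $\|\frac rn\sum_ev_ev_e^{\mathsf T}-I\|\le\varepsilon$. Such transforms exist for every $\varepsilon>0$ iff $\frac rn\one$ lies in the base polytope \cite{Barthe,HardtMoitra}. With $c=\one$, this says that all densities are equal. Corollary~\ref{cor:bits} decides this condition exactly, and its running time involves no condition number. When the condition fails, the elements of largest density span a subspace, of some dimension $d$, that contains more than $dn/r$ of the columns.

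\subsection{Lossless Rounding}

We finish by running the doubling construction in reverse. This samples from a convex decomposition of $x$ without computing the decomposition.

\begin{theorem}\label{thm:round}
Let $x\in\mathcal P(A)$, and let $2^\ell x$ be integral, where $\ell\ge1$. With $\tO(n^\omega\ell)$ expected operations in a field with at least $(n2^\ell)^{O(1)}$ elements, one can sample an independent set $I$ such that $\Pr[e\in I]=x_e$ for all $e$. If $x$ lies in the base polytope, then $I$ is a base.
\end{theorem}

\begin{proof}
The elements with $x_e=1$ form an independent set. Contract them and add them to the output. The remaining instance is dyadic, and $x$ remains in its polytope. Write $x=c/2^\ell$.

Choose $q$ at random. Using Eq.~\eqref{eq:space} and Gaussian elimination, compute for each $j$ a matrix $W^{(j)}$ with row space $\cU_j$ and at most $n$ rows. Eq.~\eqref{eq:step} gives $\rank G_0$ at the same time. Since $x\in\mathcal P(A)$, Corollary~\ref{cor:random}(2) shows that $\rank G_0=c(E)$ with probability at least $1/2$. Repeat until this happens.

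We construct sets $I_0,\dots,I_\ell$ that satisfy
\begin{equation}\label{eq:inv}
R_j(I_j)=c_j(E)+|I_j|,
\end{equation}
starting with $I_0=\emptyset$. Suppose that $I_j$ is given, and write $W=W^{(j+1)}$ and $m=\one_{C_j}+\one_{I_j}$. In Eq.~\eqref{eq:step} with $S=I_j$, we have $R_{j+1}(\emptyset)\le c_{j+1}(E)$ and $\rank\Delta\le m(E)$, by counting columns. Eq.~\eqref{eq:inv} forces equality in both. The inequality in the doubling lemma holds for every $X$. Together with Fact~\ref{fact:union}, it shows that there are sets $I',I''$, independent in $W$, with
\[
\one_{I'}+\one_{I''}=\one_{C_j}+\one_{I_j}.
\]

Finding them is a linear matroid intersection problem on two copies of $E$. One matroid is represented by $W\oplus W$, and the other allows at most $m_e$ of the two copies of $e$. Harvey's algorithm \cite{Harvey} finds a maximum common independent set of two matroids on $O(n)$ elements, represented over the same sufficiently large field, with $\tO(n^\omega)$ operations and with high probability. We check its answer and repeat if necessary. Let $I_{j+1}$ be $I'$ or $I''$, according to a fair coin. By Eq.~\eqref{eq:contract}, it satisfies Eq.~\eqref{eq:inv}.

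For $j=\ell$, Eq.~\eqref{eq:inv} says that $I_\ell$ is independent in $A$. Moreover, $\mathrm E[\one_{I_{j+1}}]=\frac12\bigl(\one_{C_j}+\mathrm E[\one_{I_j}]\bigr)$, so
\[
\mathrm E[\one_{I_\ell}]=\sum_{j<\ell}2^{j-\ell}\one_{C_j}=x.
\]
If $x(E)=\rho(E)$, then the output has expected size $\rho(E)$ and is never larger. It is therefore a base with probability one.
\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{Barthe}
F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Inventiones Mathematicae}, 134:335--361, 1998.

\bibitem{CantorKaltofen}
D.~G. Cantor and E.~Kaltofen. On fast multiplication of polynomials over arbitrary algebras. \emph{Acta Informatica}, 28:693--701, 1991.

\bibitem{ChenKao}
Z.-Z. Chen and M.-Y. Kao. Reducing randomness via irrational numbers. \emph{SIAM Journal on Computing}, 29(4):1247--1256, 2000.

\bibitem{CKL}
H.~Y. Cheung, T.~C. Kwok, and L.~C. Lau. Fast matrix rank algorithms and applications. \emph{Journal of the ACM}, 60(5), 2013.

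\bibitem{Cunningham}
W.~H. Cunningham. Testing membership in matroid polyhedra. \emph{Journal of Combinatorial Theory, Series B}, 36(2):161--188, 1984.

\bibitem{Edmonds}
J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, pages 69--87. Gordon and Breach, 1970.

\bibitem{Forster}
J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{Journal of Computer and System Sciences}, 65(4):612--625, 2002.

\bibitem{FrankMiklos}
A.~Frank and Z.~Mikl\'os. Simple push-relabel algorithms for matroids and submodular flows. \emph{Japan Journal of Industrial and Applied Mathematics}, 29:419--439, 2012.

\bibitem{Fujishige}
S.~Fujishige. Lexicographically optimal base of a polymatroid with respect to a weight vector. \emph{Mathematics of Operations Research}, 5(2):186--196, 1980.

\bibitem{FujishigeSurvey}
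S.~Fujishige. Theory of principal partitions revisited. In \emph{Research Trends in Combinatorial Optimization}, pages 127--162. Springer, 2009.

\bibitem{GGOW}
A.~Garg, L.~Gurvits, R.~Oliveira, and A.~Wigderson. Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling. \emph{Geometric and Functional Analysis}, 28:100--145, 2018.

\bibitem{GG}
J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, third edition, 2013.

\bibitem{GLS}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. The ellipsoid method and its consequences in combinatorial optimization. \emph{Combinatorica}, 1(2):169--197, 1981.

\bibitem{HardtMoitra}
M.~Hardt and A.~Moitra. Algorithms and hardness for robust subspace recovery. In \emph{Proceedings of COLT}, pages 354--375, 2013.

\bibitem{Harvey}
N.~J.~A. Harvey. Algebraic algorithms for matching and matroid problems. \emph{SIAM Journal on Computing}, 39(2):679--702, 2009. Preliminary version: arXiv:cs/0601026.

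\bibitem{IMH}
O.~H. Ibarra, S.~Moran, and R.~Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. \emph{Journal of Algorithms}, 3(1):45--56, 1982.

\bibitem{IOS}
Y.~Iwamasa, T.~Oki, and T.~Soma. Algorithmic aspects of semistability of quiver representations. arXiv:2407.06493, 2024.

\bibitem{JNSV}
C.-P. Jeannerod, V.~Neiger, \'E.~Schost, and G.~Villard. Fast computation of minimal interpolation bases in Popov form for arbitrary shifts. In \emph{Proceedings of ISSAC}, pages 295--302, 2016.

\bibitem{KoppartySaraf}
S.~Kopparty and S.~Saraf. On the CGGRT criterion for detecting bipartite perfect matchings in NC. arXiv:2607.15554, 2026.

\bibitem{LSW}
Y.~T. Lee, A.~Sidford, and S.~C.-W. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{Proceedings of FOCS}, pages 1049--1065, 2015.

\bibitem{LewinVadhan}
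D.~Lewin and S.~Vadhan. Checking polynomial identities over any field: towards a derandomization? In \emph{Proceedings of STOC}, pages 438--447, 1998.

\bibitem{Lovasz}
L.~Lov\'asz. On determinants, matchings and random algorithms. In \emph{Fundamentals of Computation Theory}, pages 565--574. Akademie-Verlag, 1979.

\bibitem{Narayanan}
H.~Narayanan. A rounding technique for the polymatroid membership problem. \emph{Linear Algebra and its Applications}, 221:41--57, 1995.

\bibitem{Quanrud}
K.~Quanrud. Faster exact and approximation algorithms for packing and covering matroids via push-relabel. arXiv:2303.01478, 2023.

\bibitem{Schrijver}
A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\end{thebibliography}
\end{small}

\end{document}
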